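\documentclass[oneside]{amsart}
\usepackage[width=165mm,top=30mm,bottom=32mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}
\renewcommand{\theteo}{\Alph{teo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ind}{\operatorname{index}}
\newcommand{\indo}{\operatorname{index}_{\mathcal O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\overline{\partial}}
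\newcommand{\ol}{\overline}

\title{The classification of complete minimal surfaces with Morse index two in $\mathbb{R}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Meeks minimal M\"obius band is the only complete minimal surface with Morse index two immersed in Euclidean three-space. The proof shows that the lower bounds of Chodosh and Maximo for the Morse index, both in the orientable and in the nonorientable case, are strict for every surface other than the catenoid and the Enneper surface. The resulting inequalities have optimal additive constants. To see this in the nonorientable case, we show that the Kusner projective plane with three flat ends has Morse index three. We also prove that an orientable complete minimal surface with Morse index three has total curvature $8\pi$, unless it has genus two and a single end of multiplicity three, and that the double cover of the Meeks band is the only minimal oriented double cover with Morse index five.
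\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the classification of complete minimal surfaces immersed in $\bR^3$ by their Morse index, that is, by the index of the second variation of area on compactly supported variations. All surfaces are connected, uniqueness is understood up to rigid motions and scaling, and total curvature means $\int_M(-\kappa)$, where $\kappa$ is the Gaussian curvature.

The two lowest values of the index are understood. Among orientable surfaces, only the plane has index zero \cite{dCP,FCS,Pog}, and only the catenoid and the Enneper surface have index one \cite{LR}. Neither value is taken by a nonorientable surface, by work of Ros \cite{Ros} and of Chodosh and Maximo \cite{CM2}. The latter paper also excludes orientable surfaces of index two.

Recently, Toro Cardona, Granada-Palacio and Miranda \cite{TGM} discovered that the value two does occur: it is the index of the minimal M\"obius band of Meeks \cite{Meeks}. They asked whether this example is unique. They proved that the minimal Klein bottle of L\'opez \cite{Lop93} has index three, and deduced that any further example would be a nonorientable surface of total curvature $10\pi$, with one end of multiplicity three and an oriented double cover of genus two. Surfaces of this type have not been classified, and the case was left open. Our main result answers their question.

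\begin{teo}\label{A}
A complete minimal surface immersed in $\bR^3$ has Morse index two if and only if it is the Meeks minimal M\"obius band.
\end{teo}

The list of complete minimal surfaces with Morse index at most two thus consists of the plane, the catenoid, the Enneper surface and the Meeks band.

Theorem \ref{A} comes from a general estimate. A complete minimal surface $M$ of finite index has finite total curvature, and so has finitely many ends, of multiplicities $d_1,\dots,d_r$. Write
\[
S=\sum_{j=1}^r(d_j+1),
\]
and let $g$ be the genus of $M$ if $M$ is orientable, and the genus of its oriented double cover otherwise. Refining the method of Ros \cite{Ros} and their own earlier work \cite{CM1}, Chodosh and Maximo \cite[Theorems 1.1 and 1.3]{CM2} proved that
\begin{equation}\label{eq:CM}
\ind(M)\ge \tfrac13(2g+2S-5)\quad\text{and}\quad \ind(M)\ge\tfrac13(g+2S-4)
\end{equation}
for orientable and nonorientable $M$, respectively. The catenoid and the Enneper surface attain the first bound, and the hypothetical surface of \cite{TGM} would attain the second. We show that no other surface attains either bound.

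\begin{teo}\label{B}
Let $M$ be a complete minimal surface of finite total curvature immersed in $\bR^3$, other than the plane, the catenoid and the Enneper surface. Then
\begin{align}
\ind(M)&\ge \tfrac13(2g+2S-4) &&\text{if $M$ is orientable,}\label{eq:Bor}\\
\ind(M)&\ge \tfrac13(g+2S-3) &&\text{if $M$ is nonorientable.}\label{eq:Bnon}
\end{align}
\end{teo}

The additive constants cannot be improved again. Montiel and Ros \cite{MR} found a surface of genus zero with four planar ends and index four, which gives equality in \eqref{eq:Bor}. Equality in \eqref{eq:Bnon} is attained by one of the projective planes constructed by Kusner \cite{Kus}, for which $g=0$ and $S=6$.

\begin{teo}\label{C}
The Kusner minimal projective plane with three flat ends has Morse index three.
\end{teo}

This surface has total curvature $10\pi$. The M\"obius band of Oliveira with the same total curvature has index four \cite[Theorem D]{TGM}. Up to $8\pi$ the total curvature determines the index \cite{TGM}, and Theorem \ref{C} shows that this fails at the next value. It also shows that the L\'opez Klein bottle is not characterized by its index among nonorientable surfaces.

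We next consider orientable surfaces of index three. None is embedded \cite[Theorem 1.7]{CM2}, and every surface of total curvature $8\pi$ has index three \cite[Corollary C]{TGM}. The orientable ones of this total curvature were classified by L\'opez \cite{Lop92}. The bound \eqref{eq:CM} leaves room for further examples of genus one, two and three. Theorem \ref{B} removes genus one and genus three.

\begin{teo}\label{D}
Let $M$ be a complete orientable minimal surface with Morse index three immersed in $\bR^3$. Then either $M$ has total curvature $8\pi$, or $M$ has genus two and exactly one end, of multiplicity three.
\end{teo}

We have not been able to decide whether the second alternative occurs, so Theorem \ref{D} falls short of a full classification by this one case.

Finally, by \cite[Theorem F]{TGM}, the oriented double cover of a complete nonorientable minimal surface has index at least five. We determine the case of equality.

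\begin{teo}\label{E}
The oriented double cover of a complete nonorientable minimal surface $M$ immersed in $\bR^3$ has Morse index five if and only if $M$ is the Meeks minimal M\"obius band.
\end{teo}

Let us outline the proof of Theorem \ref{B}. The index of $M$ depends only on its extended Gauss map $\phi:\Sigma\to\bS^2$. Let $u_1,\dots,u_k$ be the eigenfunctions of the Jacobi operator with negative eigenvalue. To every holomorphic map $\psi:\Sigma\to\bS^2$ with $\deg\psi\le\deg\phi$ we attach the $k$ vectors $\int u_i\psi\in\bR^3$. They vanish simultaneously only when $\psi$ is a rotation of $\phi$. Modulo rotations, they therefore form a section of a sum of $k$ bundles of rank three, with exactly one zero. The bounds \eqref{eq:CM} express the injectivity of the derivative of this section at its zero, and equality means that the zero is nondegenerate. This is impossible for a global reason: in the presence of a summand of odd rank, the signed number of zeros must vanish. The space of holomorphic maps may be singular and noncompact, so most of the work goes into replacing it by a suitable manifold.

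Holomorphic maps were introduced as test functions by Hersch \cite{Her} and by Yang and Yau \cite{YY}. Montiel and Ros \cite{MR} showed that a map of index one is, up to M\"obius transformations, the only one of its degree, and Lemma \ref{lem:rigid} below is the same observation for arbitrary index. Ros \cite{Ros} and Karpukhin \cite{Kar19} combined that uniqueness with the number of pencils on a Riemann surface to rule out maps of index one, and our count of zeros can be regarded as a counterpart of their argument for higher index. The linear estimate, Lemma \ref{lem:linear}, is the method of \cite{Ros,CM2} written in terms of Jacobi fields along a harmonic map, as in \cite{Kar21}. The proof of Theorem \ref{C} compares the second variation of area with an energy, in the spirit of Ejiri and Micallef \cite{EM}.

Theorems \ref{B} and \ref{C} do not rely on any index computation from \cite{TGM}. In Theorems \ref{A} and \ref{E} we use \cite{TGM} for the indices of the Meeks band, of the L\'opez Klein bottle and of their double covers. The computation for the Klein bottle there is computer-assisted.

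\medskip
\textbf{Structure of the paper.} Section \ref{sec:prelim} fixes notation and states the results that we quote. In Section \ref{sec:bound} we prove Theorem \ref{thm:main}, a lower bound for the index of an arbitrary holomorphic map to the sphere. Theorems \ref{A}, \ref{B}, \ref{D} and \ref{E} are deduced from it in Section \ref{sec:low}. Section \ref{sec:kusner} treats the Kusner surface. Appendix \ref{app} contains the topological lemma behind the count of zeros.

\section{Definitions and preliminary results}\label{sec:prelim}

\subsection{Morse index of a holomorphic map}
We identify the unit sphere $\bS^2\subset\bR^3$ with $\bC\mathbb P^1=\bC\cup\{\infty\}$ by stereographic projection. The antipodal map becomes $z\mapsto-1/\bar z$, and each $B\in SU(2)$ acts as a rotation $R_B$.

Let $\Sigma$ be a compact connected Riemann surface of genus $g$ with a smooth conformal metric. Every holomorphic map $\psi:\Sigma\to\bS^2$ satisfies
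\begin{equation}\label{eq:harm}
\Delta\psi+|\nabla\psi|^2\psi=0,\qquad \int_\Sigma|\nabla\psi|^2=8\pi\deg\psi .
\end{equation}
Given a nonconstant holomorphic map $\phi:\Sigma\to\bS^2$, of degree $d$, we consider the conformally invariant quadratic form
\[
Q(u)=\int_\Sigma|\nabla u|^2-|\nabla\phi|^2u^2 .
\]
Its index is denoted by $\ind(\phi)$. For $Z:\Sigma\to\bR^3$ we write $Q(Z)$ for the sum of the values of $Q$ on the three components of $Z$.

Suppose that $\tau$ is an antiholomorphic involution of $\Sigma$ with $\phi\circ\tau=-\phi$. We then take the metric to be $\tau$-invariant, and call a function or an $\bR^3$-valued map $Z$ \emph{odd} if $Z\circ\tau=-Z$. The index of $Q$ on odd functions is denoted by $\indo(\phi)$.

\subsection{Minimal surfaces of finite total curvature}
A complete minimal surface $M$ immersed in $\bR^3$ has finite index if and only if it has finite total curvature \cite{FC,Ros}. Assume that this is the case and that $M$ is not a plane.

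If $M$ is orientable, it is conformal to a compact Riemann surface $\Sigma$ of genus $g$ with finitely many punctures, and its Gauss map extends to a holomorphic map $\phi:\Sigma\to\bS^2$, of some degree $d$ \cite{Oss}. By \cite{FC} and the Jorge--Meeks formula \cite{JM},
\begin{equation}\label{eq:JMor}
\ind(M)=\ind(\phi),\qquad \int_M(-\kappa)=4\pi d,\qquad 2d=2g-2+S .
\end{equation}
If $M$ is nonorientable, let $\Sigma$, $g$, $\phi$ and $d$ refer to its oriented double cover. The deck transformation extends to an antiholomorphic involution $\tau$ of $\Sigma$ with $\phi\circ\tau=-\phi$, and each end of $M$ lifts to two ends of the same multiplicity. We have
\begin{equation}\label{eq:JMnon}
\ind(M)=\indo(\phi),\qquad \int_M(-\kappa)=2\pi d,\qquad d=g-1+S ,
\end{equation}
where $S$ is the sum over the ends of $M$; see \cite[Theorem 2.4]{TGM} and \cite[Section 2]{CM2}. In both cases, by \cite[Section 2]{CM2},
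\begin{equation}\label{eq:S4}
S\ge4 .
\end{equation}

\subsection{Previous classification results}
We quote the following facts about complete minimal surfaces immersed in $\bR^3$.

\begin{thm}\label{thm:known}\leavevmode
\begin{itemize}
\item[(a)] \cite{Oss,LR} The orientable surfaces of total curvature $4\pi$ are the catenoid and the Enneper surface. Both have index one.
\item[(b)] \cite{Sch} An orientable surface of finite total curvature with exactly two ends, both of multiplicity one, is a catenoid.
\item[(c)] \cite[Theorem 1.5]{CM2} No orientable surface has index two.
\item[(d)] \cite{Meeks,Lop96} The nonorientable surfaces of total curvature at most $8\pi$ are the Meeks M\"obius band and the L\'opez Klein bottle.
\item[(e)] \cite[Theorems A, B and F]{TGM} The Meeks band has index two and the L\'opez Klein bottle has index three. Their oriented double covers have index five and seven, respectively.
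\end{itemize}
\end{thm}

\section{A lower bound for the Morse index of a holomorphic map}\label{sec:bound}

This section is devoted to the following theorem, in which no minimal surface appears.

\begin{thm}\label{thm:main}
Let $\phi:\Sigma\to\bS^2$ be a holomorphic map of degree $d\ge1$ on a compact Riemann surface of genus $g$.
\begin{itemize}
\item[(i)] If $\ind(\phi)\ge2$, then $3\ind(\phi)\ge4d-2g$.
\item[(ii)] Let $\tau$ be an antiholomorphic involution of $\Sigma$ with $\phi\circ\tau=-\phi$. If $\indo(\phi)\ge1$, then $3\indo(\phi)\ge 2d-g-1$.
\end{itemize}
\end{thm}

The identity map of $\bS^2$ shows that the lower bounds assumed on the index cannot be dropped. We prove the two parts together, and refer to them as the \emph{orientable setting} and the \emph{odd setting}. We put
\[
\begin{array}{lll}
k=\ind(\phi), & n=4d-2g-1 & \text{in the orientable setting,}\\[2pt]
k=\indo(\phi), & n=2d-g-2 & \text{in the odd setting.}
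\end{array}
\]
In both settings the assertion is that $3k>n$.

\subsection{Holomorphic maps as test functions}
Let $u_1,\dots,u_k$ be orthonormal eigenfunctions of $-\Delta-|\nabla\phi|^2$ with negative eigenvalues. In the odd setting they are taken to be odd. In the orientable setting we take $u_1$ to be the first eigenfunction, so that $u_1>0$. For $Z:\Sigma\to\bR^3$ define
\[
m(Z)=\Big(\int_\Sigma u_1Z,\dots,\int_\Sigma u_kZ\Big)\in(\bR^3)^k .
\]
Note that $m(\phi)=0$, because the components of $\phi$ are eigenfunctions with eigenvalue zero. If $Z$ is smooth, and odd in the odd setting, then
\begin{equation}\label{eq:var}
m(Z)=0\ \text{ and }\ Q(Z)\le0\quad\Longrightarrow\quad Q(Z)=0\ \text{ and }\ \Delta Z+|\nabla\phi|^2Z=0 ,
\end{equation}
as one sees by expanding the components of $Z$ in eigenfunctions.

\begin{lema}\label{lem:rigid}
Let $\psi:\Sigma\to\bS^2$ be a holomorphic map, possibly constant, with $\deg\psi\le d$. In the odd setting assume that $\psi$ is odd. If $m(\psi)=0$, then $\psi=R\circ\phi$ for some $R\in SO(3)$.
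\end{lema}

\begin{proof}
Since $|\psi|=1$, equation \eqref{eq:harm} gives $Q(\psi)=8\pi(\deg\psi-d)\le0$. By \eqref{eq:var}, $\Delta\psi+|\nabla\phi|^2\psi=0$. Comparing with \eqref{eq:harm}, we get $|\nabla\psi|^2=|\nabla\phi|^2$. Both maps are holomorphic, so they pull back the round metric to the same tensor. On a small disk where $\phi$ is a diffeomorphism, $\psi\circ\phi^{-1}$ is therefore an orientation-preserving local isometry of $\bS^2$, hence the restriction of a rotation $R$. By the identity theorem, $\psi=R\circ\phi$ on $\Sigma$.
\end{proof}

We regard a holomorphic section of $\phi^*T\bS^2$ as a map $V:\Sigma\to\bR^3$ with $\langle V,\phi\rangle=0$. Let $W$ be the real vector space of these sections in the orientable setting, and of the odd ones in the odd setting. In both settings $W$ contains the three-dimensional space
\[
W_0=\{a\times\phi: a\in\bR^3\}.
\]
The bundle $\phi^*T\bS^2$ has degree $2d$, so by the Riemann--Roch theorem its space of holomorphic sections has complex dimension at least $2d-g+1$. In the odd setting, $V\mapsto-V\circ\tau$ is an involution of this space which anticommutes with the complex structure $V\mapsto\phi\times V$, and $W$ is its fixed space. Thus $\dim W\ge 2(2d-g+1)$ in the orientable setting and $\dim W\ge 2d-g+1$ in the odd setting. In both,
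\begin{equation}\label{eq:dimW}
\dim W/W_0\ge n .
\end{equation}

\begin{lema}\label{lem:linear}
The kernel of $m:W\to(\bR^3)^k$ is $W_0$. In particular $3k\ge n$, and if $3k=n$, then $m$ induces an isomorphism $W/W_0\to(\bR^3)^k$.
\end{lema}

\begin{proof}
Since $m(\phi)=0$, the kernel contains $W_0$. Let $V\in W$. Near any point, $V$ is the derivative at $t=0$ of a family of locally defined holomorphic maps $\psi_t$ with $\psi_0=\phi$. Differentiating the first equation in \eqref{eq:harm} gives
\begin{equation}\label{eq:jac}
\Delta V+|\nabla\phi|^2V=-2\langle\nabla\phi,\nabla V\rangle\,\phi .
\end{equation}
Taking the inner product with $V$ and integrating, we find $Q(V)=0$.

Now suppose that $m(V)=0$. By \eqref{eq:var} and \eqref{eq:jac}, $\langle\nabla\phi,\nabla V\rangle=0$. On a small disk where $\phi$ is a diffeomorphism we can write $V=\xi\circ\phi$, with $\xi$ a conformal vector field on an open subset of $\bS^2$, and
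\[
\langle\nabla\phi,\nabla V\rangle=\tfrac12|\nabla\phi|^2\,(\operatorname{div}\xi)\circ\phi .
\]
So $\xi$ is conformal and divergence-free, hence a Killing field: $\xi(x)=a\times x$. The holomorphic section $V-a\times\phi$ vanishes on a disk, and therefore everywhere. The last assertions follow from \eqref{eq:dimW}.
\end{proof}

In view of \eqref{eq:JMor} and \eqref{eq:JMnon}, the inequality $3k\ge n$ is exactly \eqref{eq:CM}. It remains to exclude $3k=n$.

\subsection{A family of holomorphic maps}
A holomorphic map of degree at most $d$ is the quotient of two sections of a line bundle of degree $d$. The dimension of the space of sections may jump as the bundle varies. To obtain a manifold, we use bundles of larger degree and treat the vanishing of the sections on a fixed finite set as an additional equation.

Let $L=\phi^*\mathcal O(1)$, with the Hermitian metric pulled back from $\bC\mathbb P^1$. Concretely, a section of $L^e$ is a function $s(x,v)$, defined for $x\in\Sigma$ and $v\in\bC^2\setminus\{0\}$ with $[v]=\phi(x)$, which is homogeneous of degree $e$ in $v$. The sections $\sigma_i(x,v)=v_i$ of $L$ are holomorphic and have no common zero, and $\phi=[\sigma_1:\sigma_2]$.

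Fix an integer $b\ge1$ with $(2b+1)d>2g-2$, and a set $A\subset\bS^2$ of $2b$ regular values of $\phi$ which is invariant under the antipodal map. Put
\[
D=\phi^{-1}(A),\qquad \delta=\#D=2bd,\qquad E=L^{2b+1}.
\]
Let $\rho$ be the section of $L^{2b}$ given by a homogeneous polynomial with simple zeros at the points of $A$. It vanishes exactly on $D$, to first order. We scale it so that $\|\rho\sigma_1\|^2+\|\rho\sigma_2\|^2=1$ in the $L^2$ norm.

Let $H$ be the space of real harmonic one-forms $\alpha$ on $\Sigma$, subject in the odd setting to $\tau^*\alpha=-\alpha$. Its dimension is $2g$ in the orientable setting. It is $g$ in the odd setting, because $\tau^*$ anticommutes with the Hodge star. For $\alpha\in H$ define
\[
E_\alpha=\{s\in C^\infty(\Sigma,E):\ \db s+i\alpha^{0,1}s=0\}.
\]
Equivalently, $s\in E_\alpha$ if $e^{i\theta}s$ is holomorphic for every local primitive $\theta$ of $\alpha$. This is the space of holomorphic sections for a holomorphic structure on $E$, and $\deg E=d+\delta>2g-2$. Hence all the elliptic operators $\db+i\alpha^{0,1}$ are surjective, and their kernels $E_\alpha$ form a smooth complex vector bundle over $H$ of rank
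\[
h=d+\delta-g+1 .
\]

In the odd setting there is an antilinear operator $j$ on sections of $L^e$, given by
\[
(js)(x,v)=\ol{s\big(\tau(x),(\bar v_2,-\bar v_1)\big)} .
\]
It is multiplicative, it acts on functions by $jf=\ol{f\circ\tau}$, and it takes local holomorphic sections to local holomorphic sections. Moreover $j^2=(-1)^e$, $j\sigma_1=\sigma_2$ and $j\sigma_2=-\sigma_1$. Since $j\rho$ and $\rho$ have the same zeros, we may multiply $\rho$ by a unit complex number so that $j\rho=\rho$. If $e^{i\theta}s$ is holomorphic, then so is $e^{-i\theta\circ\tau}js$, and $-\theta\circ\tau$ is again a local primitive of $\alpha$. Thus $j$ preserves each $E_\alpha$, and $j^2=-1$ there.

Let $\ol N$ be the manifold of triples
\[
p=(\alpha,s_1,s_2),\qquad \alpha\in H,\quad s_1,s_2\in E_\alpha,\quad \|s_1\|^2+\|s_2\|^2=1,
\]
with the further condition $s_2=js_1$ in the odd setting. Let $N\subset\ol N$ be the open subset where $s_1$ and $s_2$ are linearly independent over $\bC$. In the odd setting $N=\ol N$, because $j$ is antilinear and $j^2=-1$. We have the distinguished point
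\[
p_0=(0,\rho\sigma_1,\rho\sigma_2)\in N .
\]

Each $p\in\ol N$ defines a holomorphic map $\psi_p=[s_1:s_2]:\Sigma\to\bS^2$, extended across the finitely many common zeros of $s_1$ and $s_2$. It is constant exactly when $p\notin N$, and $\psi_{p_0}=\phi$. In the odd setting $\psi_p$ is odd: applying $j$ to $s_1=Gs_2$, where $G=s_1/s_2$, gives $s_2=-\ol{G\circ\tau}\,s_1$, that is, $G\circ\tau=-1/\ol G$.

Let $Y$ be the space of pairs $(y_1,y_2)$ of sections of $E$ over the finite set $D$, with $y_2=jy_1$ in the odd setting. Its real dimension is $4\delta$ in the orientable setting and $2\delta$ in the odd setting. Define
\[
o:\ol N\to Y,\quad o(p)=(s_1|_D,s_2|_D),\qquad\qquad \mu=(\mu_1,\dots,\mu_k):\ol N\to(\bR^3)^k,\quad \mu(p)=m(\psi_p).
\]
The map $o$ is smooth. The map $\mu$ is continuous, by dominated convergence: if $p_\ell\to p$, then $\psi_{p_\ell}\to\psi_p$ pointwise away from the common zeros of the two sections in $p$.

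We now divide by the symmetries. Let $\cG$ be the group of smooth maps $\chi:\Sigma\to U(1)$ for which $\lambda_\chi=-i\chi^{-1}d\chi$ is harmonic, subject in the odd setting to $\chi\circ\tau=\bar\chi$. The group
\[
\Gamma=(\cG\times SU(2))/\{\pm(1,I)\}
\]
acts on $\ol N$, on $Y$ and on $\bR^3$ by
\[
(\chi,B)\cdot(\alpha,s)=(\alpha-\lambda_\chi,\chi Bs),\qquad (\chi,B)\cdot y=\chi|_D\,By,\qquad (\chi,B)\cdot a=R_Ba ,
\]
where $s=(s_1,s_2)$ and $y=(y_1,y_2)$ are written as columns. In the odd setting the condition $s_2=js_1$ is preserved, because $j$ commutes with multiplication by $\chi$, and $j(a_1s_1+a_2s_2)=-\bar a_2s_1+\bar a_1s_2$ for $a_1,a_2\in\bC$. Since $\psi_{(\chi,B)\cdot p}=R_B\circ\psi_p$, the maps $o$ and $\mu_i$ are equivariant.

\begin{lema}\label{lem:quotient}
The space $\ol N/\Gamma$ is compact, and $\cN=N/\Gamma$ is an orientable manifold of dimension $n+\dim Y$. The vector bundles $\cY=N\times_\Gamma Y$ and $\cE=N\times_\Gamma\bR^3$ over $\cN$ are orientable.
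\end{lema}

\begin{proof}
The kernel of $\chi\mapsto\lambda_\chi$ consists of the constants: it is $U(1)$ in the orientable setting and $\{\pm1\}$ in the odd setting. So $\dim\Gamma$ is $4$ and $3$, respectively. The image is the set $\Lambda$ of forms in $H$ with periods in $2\pi\bZ$. To see this in the odd setting, take $\lambda\in\Lambda$ and any $\chi:\Sigma\to U(1)$ with $\lambda_\chi=\lambda$. Then $\chi\cdot(\chi\circ\tau)$ is a constant $c$, and $\chi/\sqrt c\in\cG$. As $\tau^*$ preserves integral cohomology, $\Lambda$ is a lattice of full rank in $H$ in both settings. The fibres of $\ol N\to H$ are spheres, so the action is proper and $\ol N/\Gamma$ is compact.

If $(\chi,B)$ fixes a point of $N$, then $\chi$ is constant, and $\chi B=I$ by linear independence. Thus $(\chi,B)=\pm(1,I)$, and the action on $N$ is free. Hence $\cN$ is a manifold. Its dimension is
\[
(2g+4h-1)-4=n+4\delta\qquad\text{or}\qquad (g+2h-1)-3=n+2\delta ,
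\]
according to the setting.

The manifold $N$ is open in the sphere bundle of a complex vector bundle over $H$, with fibre $E_\alpha\oplus E_\alpha$ or, through $s_1$, $E_\alpha$. Likewise $Y$ is a complex vector space. The group $\cG$ acts by translations on $H$, complex-linearly on these fibres and on $Y$, and trivially on $\bR^3$ and on the Lie algebra of $\Gamma$. The group $SU(2)$ is connected. So $\Gamma$ preserves orientations of $N$, $Y$, $\bR^3$ and its own Lie algebra, which gives the claims on orientability.
\end{proof}

From now on we also view $(o,\mu)$ as a continuous section of $\cY\oplus\cE^{\oplus k}$ over $\cN$.

\subsection{The zeros of the section}

\begin{prop}\label{prop:unique}
The only zero of $(o,\mu)$ in $\cN$ is $[p_0]$.
\end{prop}

\begin{proof}
Clearly $o(p_0)=0$ and $\mu(p_0)=m(\phi)=0$. Conversely, let $p=(\alpha,s_1,s_2)$ be a zero. Since $s_1$ and $s_2$ vanish on $D$, the quotients $s_i/\rho$ are holomorphic sections of $L$ for the operator $\db+i\alpha^{0,1}$. This bundle has degree $d$, so $\deg\psi_p\le d$. By Lemma \ref{lem:rigid}, after acting by $SU(2)$ we may assume that $\psi_p=\phi$.

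As $\sigma_1$ and $\sigma_2$ have no common zero, $s_i=f\rho\sigma_i$ for a smooth function $f$, and $e^{i\theta}f$ is holomorphic for every local primitive $\theta$ of $\alpha$. By the maximum principle $|f|$ is constant, and the normalization gives $|f|=1$. Then $e^{i\theta}f$ is locally constant, so $\lambda_f=-\alpha$. In the odd setting, $s_2=js_1$ gives $f=\ol{f\circ\tau}$. Hence $f\in\cG$ and $p=(f,I)\cdot p_0$.
\end{proof}

\begin{prop}\label{prop:local}
If $3k=n$, then the local degree of $(o,\mu)$ at $[p_0]$ is $\pm1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:quotient}, the rank of $\cY\oplus\cE^{\oplus k}$ equals $\dim\cN$. By Lemma \ref{lem:linear}, $\dim W/W_0=n$.

\emph{Step 1: $o$ is a submersion at $p_0$.} Let $T\subset T_{p_0}N$ be the kernel of the differential of $o$, and let $T_0\subset T$ be the tangent space to the orbit of $p_0$. By Lemma \ref{lem:quotient},
\begin{equation}\label{eq:dimT}
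\dim T/T_0\ge n,
\end{equation}
with equality if and only if $o$ is a submersion at $p_0$.

An element $(\dot\alpha,\dot s_1,\dot s_2)$ of $T$ satisfies $\db\dot s_i=-i\dot\alpha^{0,1}\rho\sigma_i$ and $\dot s_i|_D=0$. If $\theta$ is a local primitive of $\dot\alpha$, then $\dot s_i+i\theta\rho\sigma_i$ is holomorphic and vanishes on $D$. So $a_i=\dot s_i/\rho$ is a smooth section of $L$, and
\[
\db a_i=-i\dot\alpha^{0,1}\sigma_i .
\]
It follows that $a_1\sigma_2-a_2\sigma_1$ is a holomorphic section of $L^2\cong\phi^*T\bS^2$. Call the corresponding vector field $V$; in the stereographic coordinate it is $(a_1\sigma_2-a_2\sigma_1)/\sigma_2^2$. On $\Sigma\setminus D$ it is the derivative of $\psi_p$ in the direction $(\dot\alpha,\dot s_1,\dot s_2)$. In particular, it is odd in the odd setting. We obtain a linear map
\[
\beta:T\to W,\qquad \beta(\dot\alpha,\dot s_1,\dot s_2)=V,
\]
with $\beta(T_0)=W_0$.

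Suppose that $V=0$. Then $a_i=f\sigma_i$ for a smooth function $f$ with $\db f=-i\dot\alpha^{0,1}$. A harmonic form is orthogonal to the image of $\db$, so $\dot\alpha=0$ and $f$ is constant. Differentiating the normalization gives $\re f=0$. In the orientable setting, our vector is then tangent to the orbit of the constants $U(1)\subset\cG$. In the odd setting, $\dot s_2=j\dot s_1$ forces $f$ to be real, so $f=0$. Thus $\ker\beta\subset T_0$, and $\beta$ induces an injective map $T/T_0\to W/W_0$. By \eqref{eq:dimT} this map is an isomorphism, and $o$ is a submersion at $p_0$.

\emph{Step 2: the restriction of $\mu$ to $o^{-1}(0)$.} By Step 1, $o^{-1}(0)$ is near $p_0$ a submanifold with tangent space $T$. On this submanifold we have $\psi_p=[s_1/\rho:s_2/\rho]$. The sections $s_i/\rho$ depend smoothly on $p$. Near a point of $D$, this follows by applying the Cauchy integral formula to the holomorphic sections $e^{i\theta}s_i/\rho$, where $\theta$ is the primitive of $\alpha$ vanishing at that point. For $p$ close to $p_0$ they have no common zero. So $\mu$ is smooth on $o^{-1}(0)$ near $p_0$, with differential $m\circ\beta$ at $p_0$. By Step 1 and Lemma \ref{lem:linear}, this differential induces an isomorphism $T/T_0\to(\bR^3)^k$.

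\emph{Step 3: the local degree.} Trivialize the bundles near $[p_0]$ by a local section of $N\to\cN$. By Step 1 there are coordinates $(x,y)\in\bR^n\times Y$, centred at $[p_0]$, in which $o(x,y)=y$. By Step 2, $x\mapsto\mu(x,0)$ is a local diffeomorphism at $0$. Near the origin, the continuous maps
\[
(x,y)\mapsto\big(y,\mu(x,ty)\big),\qquad 0\le t\le1,
\]
vanish only at the origin, so they all have the same local degree. For $t=1$ we get $(o,\mu)$, and for $t=0$ a local diffeomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:linear}, $3k\ge n$. Suppose that $3k=n$. Since $k\ge1$, we may split
\[
\cY\oplus\cE^{\oplus k}=\cF\oplus\cE,\qquad (o,\mu)=(f,\mu_k),\qquad f=(o,\mu_1,\dots,\mu_{k-1}).
\]

We claim that the zero set of $f$ in $\cN$ is compact. In the odd setting $\cN=\ol N/\Gamma$ is itself compact. In the orientable setting $k\ge2$, so $\mu_1$ is one of the components of $f$. If $p\in\ol N\setminus N$, then $\psi_p$ is a constant unit vector, and $|\mu_1(p)|=\int u_1>0$. Hence the zero set of $f$ in $\ol N$ is a closed invariant set contained in $N$, and its quotient is compact by Lemma \ref{lem:quotient}.

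The manifold $\cN$ and the bundles $\cF$ and $\cE$ are orientable, and $\cE$ has rank three. By Lemma \ref{lem:euler}, the local degrees of $(o,\mu)$ at its zeros add up to zero. By Propositions \ref{prop:unique} and \ref{prop:local}, they add up to $\pm1$. This contradiction shows that $3k\ge n+1$.
\end{proof}

\section{Minimal surfaces with low Morse index}\label{sec:low}

We keep the notation of Section \ref{sec:prelim}.

\begin{proof}[Proof of Theorem \ref{B}]
Let $M$ be orientable. By Theorem \ref{thm:known}(a), $d\ge2$. By Lemma \ref{lem:linear}, \eqref{eq:JMor} and \eqref{eq:S4},
\[
3\ind(\phi)\ge4d-2g-1=2d+S-3\ge5 .
\]
So $\ind(\phi)\ge2$, and Theorem \ref{thm:main}(i) gives $3\ind(M)\ge4d-2g=2g+2S-4$.

Let $M$ be nonorientable. By Lemma \ref{lem:linear}, \eqref{eq:JMnon} and \eqref{eq:S4},
\[
3\indo(\phi)\ge2d-g-2=g+2S-4>0 .
\]
So Theorem \ref{thm:main}(ii) applies, and gives $3\ind(M)\ge2d-g-1=g+2S-3$.
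\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The Meeks band has index two by Theorem \ref{thm:known}(e). Conversely, let $M$ have index two. Then $M$ has finite total curvature, and it is nonorientable by Theorem \ref{thm:known}(c). Inequality \eqref{eq:Bnon} reads $g+2S\le9$. Together with \eqref{eq:S4}, this forces $S=4$ and $g\le1$. By \eqref{eq:JMnon}, $d\le4$, so the total curvature of $M$ is at most $8\pi$. By Theorem \ref{thm:known}(d), $M$ is the Meeks band or the L\'opez Klein bottle, and the latter has index three.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Inequality \eqref{eq:Bor} reads $2g+2S\le13$, that is, $g+S\le6$. By \eqref{eq:JMor} and \eqref{eq:S4}, $S$ is even and at least four. The possibilities for $(g,S)$ are therefore
\[
(0,4),\qquad(0,6),\qquad(1,4),\qquad(2,4).
\]
In the first case $d=1$, and $M$ would have index one. In the second and third cases $d=2$, so the total curvature is $8\pi$. In the last case $M$ has either two ends of multiplicity one or a single end of multiplicity three, and Theorem \ref{thm:known}(b) excludes the former.
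\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
The double cover of the Meeks band has index five by Theorem \ref{thm:known}(e). Conversely, suppose that the double cover $\widetilde M$ of $M$ has index five. Then both surfaces have finite total curvature. The sum over the ends of $\widetilde M$ is $2S$, so \eqref{eq:Bor} applied to $\widetilde M$ gives $2g+4S\le19$. Hence $S=4$ and $g\le1$, and $M$ has total curvature at most $8\pi$. The double cover of the L\'opez Klein bottle has index seven, so $M$ is the Meeks band.
\end{proof}

\begin{remark}
A nonorientable surface of index three satisfies $g+2S\le12$ by \eqref{eq:Bnon}. Hence $d=g-1+S\le11-S\le7$, and its total curvature is at most $14\pi$.
\end{remark}

\section{The Kusner minimal projective plane}\label{sec:kusner}

Put $c=\sqrt5$. Kusner \cite{Kus} showed that the Weierstrass data
\[
G=\frac{z^2(z^3-c)}{cz^3+1},\qquad \eta=\frac{i\,(cz^3+1)^2}{(z^6+cz^3-1)^2}\,dz
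\]
on the Riemann sphere, with the involution $\tau(z)=-1/\bar z$, define a complete minimal immersion of a projective plane with three punctures, whose ends are flat and embedded. Here $g=0$, $S=6$ and $d=5$, so Theorem \ref{B} shows that the index is at least three. For the opposite inequality we use a lower bound for $Q$ which is valid for any rational map.

\begin{lema}\label{lem:bez}
Let $\phi$ be given in the stereographic coordinate by $G=P/R$, where $P$ and $R$ are coprime polynomials and $\max(\deg P,\deg R)=d\ge1$. Let $\omega=P'R-PR'$, and define $c_{ab}$ by
\[
\left(\frac{P(z)R(w)-P(w)R(z)}{z-w}\right)^2=\sum_{a,b=0}^{2d-2}c_{ab}\,z^aw^b .
\]
Then every smooth real function $u$ on the Riemann sphere satisfies
\[
Q(u)\ge\frac{16}{\pi}\re\sum_{a,b}c_{ab}\,\nu_a\nu_b,\qquad\text{where}\quad \nu_a=i\int_\bC\frac{u\,\ol\omega\,z^a}{(|P|^2+|R|^2)^2}\,dA
\]
and $dA$ is the Lebesgue measure.
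\end{lema}

\begin{proof}
A dot denotes the complex bilinear product on $\bC^3$. Differentiating $\phi=(2\re G,2\im G,|G|^2-1)/(1+|G|^2)$ gives
\[
u\,\phi_{\bar z}=f\,\Phi,\qquad f=\frac{u\,\ol\omega}{(|P|^2+|R|^2)^2},\qquad \Phi=\big(R^2-P^2,\ i(R^2+P^2),\ 2PR\big),
\]
and one checks that
\begin{equation}\label{eq:PhiPhi}
\Phi(z)\cdot\Phi(w)=-2\big(P(z)R(w)-P(w)R(z)\big)^2 .
\end{equation}
Since the sphere has genus zero, there is a smooth $\bC^3$-valued function $F$ on it with $\db F=u\,\db\phi$ and $F(\infty)=0$. It is the Cauchy transform of $f\Phi$, so
\[
F_z(z)=-\frac1\pi\,\mathrm{p.v.}\!\int_\bC\frac{f(w)\Phi(w)}{(z-w)^2}\,dA(w).
\]
Taking the product with $F_{\bar z}(z)=f(z)\Phi(z)$ removes the singularity, by \eqref{eq:PhiPhi}. As $f=O(|z|^{-2d-2})$, the resulting integrals converge absolutely, and
\begin{equation}\label{eq:BF}
\int\nabla F\cdot\nabla F=4\int_\bC F_z\cdot F_{\bar z}\,dA=-\frac8\pi\sum_{a,b}c_{ab}\,\nu_a\nu_b .
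\end{equation}

Let $X=u\phi$ and $I=\int u^2|\nabla\phi|^2$. Integration by parts gives
\[
\int|\nabla X|^2=\int|\nabla u|^2+I,\qquad
\int\nabla X\cdot\nabla F=4\int_\bC X_z\cdot F_{\bar z}\,dA=I,\qquad
\int|\nabla F|^2=4\int_\bC|F_{\bar z}|^2\,dA=I .
\]
Using $2|\nabla\re F|^2=|\nabla F|^2+\re(\nabla F\cdot\nabla F)$, we conclude that
\[
0\le\int|\nabla(X-2\re F)|^2=Q(u)+2\re\int\nabla F\cdot\nabla F .
\]
The lemma follows from \eqref{eq:BF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We apply Lemma \ref{lem:bez} with $P=z^5-cz^2$ and $R=cz^3+1$. Then $\omega=2cz^7+10z^4-2cz$, and
\[
\frac{P(z)R(w)-P(w)R(z)}{z-w}=z^4+z^3w+6z^2w^2+zw^3+w^4+c\,(z^3w^3-1)(z+w).
\]
Squaring, we find that the nonzero coefficients $c_{ab}=c_{ba}$ with $a\le b$ are
\begin{gather*}
c_{02}=c_{68}=5,\qquad c_{11}=c_{77}=10,\qquad c_{08}=1,\qquad c_{17}=2,\qquad c_{26}=13,\qquad c_{35}=4,\qquad c_{44}=20,\\
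c_{38}=-c_{05}=2c,\qquad c_{47}=-c_{14}=4c,\qquad c_{56}=-c_{23}=14c .
\end{gather*}

Let $u$ be odd. The area element of the metric pulled back by $\phi$ is $dA_\phi=4|\omega|^2(|P|^2+|R|^2)^{-2}dA$, and it is $\tau$-invariant. We have
\[
\nu_a=\frac i4\int u\,\frac{z^a}{\omega}\,dA_\phi
\qquad\text{and}\qquad
\frac{z^a}{\omega}\circ\tau=(-1)^a\,\ol{\left(\frac{z^{8-a}}{\omega}\right)} ,
\]
the second identity because $\omega(-1/\bar z)=\ol{\omega(z)}/\bar z^8$. Changing variables by $\tau$ gives
\[
\nu_{8-a}=(-1)^a\,\ol{\nu_a}.
\]
Write $\nu_1=x+iy$ and $\nu_4=t$, with $x,y,t$ real, so that $\nu_7=-x+iy$. The terms of $\sum c_{ab}\nu_a\nu_b$ with $a,b\in\{1,4,7\}$ add up to
\[
16x^2-16c\,xt+20t^2-24y^2=4(2x-ct)^2-24y^2 .
\]
Since $\nu_8=\ol{\nu_0}$, $\nu_5=-\ol{\nu_3}$ and $\nu_2=\ol{\nu_6}$, the remaining terms add up to twice
\begin{multline*}
|\nu_0|^2-4|\nu_3|^2+13|\nu_6|^2+2\re\big(2c\,\nu_0\ol{\nu_3}+5\,\nu_0\ol{\nu_6}-14c\,\nu_3\ol{\nu_6}\big)\\
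=|\nu_0+2c\,\nu_3+5\nu_6|^2-24\,|\nu_3+c\,\nu_6|^2+108\,|\nu_6|^2 .
\end{multline*}
Hence $Q(u)\ge0$ for every odd $u$ satisfying the three real linear conditions
\[
\im\nu_1=0,\qquad \nu_3+c\,\nu_6=0 .
\]
So $\indo(\phi)\le3$. Together with \eqref{eq:JMnon} and Theorem \ref{B}, this completes the proof.
\end{proof}

\appendix
\section{Sections of bundles with a summand of odd rank}\label{app}

The next lemma is a version of the classical fact that an oriented vector bundle of odd rank has vanishing Euler number.

\begin{lema}\label{lem:euler}
Let $\cN$ be an oriented manifold without boundary, and let $\cF$ and $\cE$ be oriented real vector bundles over $\cN$ whose ranks add up to $\dim\cN$. Suppose that $\cE$ has odd rank. Let $(f,e)$ be a continuous section of $\cF\oplus\cE$ with finitely many zeros, such that $f^{-1}(0)$ is compact. Then the local degrees of $(f,e)$ at its zeros add up to zero.
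\end{lema}

\begin{proof}
A continuous section of $\cF\oplus\cE$ with compact zero set has an integer intersection number with the zero section. This number is the sum of the local degrees when the zeros are isolated, and it is invariant under homotopies whose zeros stay in a fixed compact set. The zeros of the sections $(f,te)$, $-1\le t\le1$, all lie in $f^{-1}(0)$. So $(f,e)$ and $(f,-e)$ have the same intersection number. On the other hand, these two sections have the same zeros, with opposite local degrees, because $-\mathrm{id}$ reverses the orientation of the fibres of $\cE$. The common intersection number is therefore zero.
\end{proof}

\end{document}
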